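\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}

\begin{document}
\title{\bf One-Big-Droplet Principle and Stable Fluctuations\\ for the Inverse-Square Ising Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the large deviations and the fluctuations of the magnetization in the plus phase of the one-dimensional Ising ferromagnet with couplings asymptotic to $n^{-2}$, below the critical temperature. Let $M$ be the spontaneous magnetization and put $\alpha=2\beta M^2-1$. For every $\beta>\beta_c$ we obtain exact asymptotics for macroscopic deviations of the magnetization profile. They are caused by a single droplet of the minus phase, whose length is governed by a L\'evy measure of index $\alpha$. This gives the limit law of phase separation. When $\alpha<2$, the susceptibility is infinite, and we prove that the rescaled magnetization converges to a spectrally negative $\alpha$-stable L\'evy process. When $\alpha>2$, the limit is Brownian. No low-temperature expansion is used.

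\medskip
\noindent{\it MSC 2020 subject classifications:} Primary 82B20, 60F05; secondary 60F10, 60G52, 60K35.

\smallskip
\noindent{\it Keywords and phrases:} long-range Ising model, intermediate phase, stable limit, phase separation, regular variation, one-big-jump principle.
\end{abstract}

\section{Introduction and main results}

How the magnetization of a pure phase fluctuates depends on the cost of inserting a droplet of the opposite phase. For short-range ferromagnets this cost is proportional to the surface of the droplet. Large droplets are then far too rare to affect typical fluctuations, which are Gaussian. For the Ising chain with inverse-square interaction the cost is only logarithmic in the length. Droplets of all sizes appear with polynomial frequency, and the largest one in a long interval may outweigh all the others.

In this paper we show that these droplets behave like the jumps of a heavy-tailed L\'evy process, and we use this to identify the scaling limit of the magnetization. In part of the ordered phase the limit is a non-Gaussian stable process, with an index that varies with the temperature.

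\subsection{Background and related results}

Fr\"ohlich and Spencer \cite{FS} proved that the inverse-square chain orders at low temperature. Aizenman, Chayes, Chayes and Newman \cite{ACCN}, building on \cite{AN}, showed that $\beta M^2\ge1$ whenever $M>0$, so that the magnetization jumps at $\beta_c$. The size of the jump is the subject of the recent preprint \cite{Bh}, which we do not use. At very low temperature the truncated correlations decay like the coupling; see Imbrie \cite{Im} and the recent cluster expansion of Bissacot and Corsini \cite{BC}. Imbrie and Newman \cite{IN} discovered an intermediate ordered phase in which they decay more slowly, and in which the susceptibility can be infinite.

For ferromagnets with finite susceptibility, the central limit theorem and the invariance principle are due to Newman \cite{Ne} and Newman and Wright \cite{NW}. Normal approximation for subcritical long-range models is studied in \cite{LSXX}. These results do not apply in the part of the Imbrie--Newman phase where the susceptibility diverges. To our knowledge, no limit theorem for the fluctuations was known there.

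Phase separation in long-range chains has been treated by contour expansions at very low temperature. Cassandro, Merola, Picco and Rozikov \cite{CMPR} located the interface created by opposite boundary conditions. Cassandro, Merola and Picco \cite{CMP} proved that a magnetization constraint creates a single droplet, for a range of interactions that decay more slowly than $n^{-2}$.

Our one-big-droplet picture follows the one-big-jump picture in the work of Wu and Xu \cite{WX} on first passage of heavy-tailed L\'evy processes. They count exceptional jumps and excursions with a compensation formula, and show that paths with two of them are negligible. The probability of a distant window is then read off from a locally regularly varying L\'evy measure. Here a droplet replaces the jump, the spin-flip identity \eqref{flip} is loosely analogous to the compensation formula, and a third domain wall to the second jump. The new difficulty is that no L\'evy measure is given and nothing is independent. We construct the measure and prove its local regular variation in Proposition~\ref{P:intensity}.

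Several tools are borrowed. The exchange of two copies on disagreement clusters is that of \cite{Sh,AHP}. Lemma~\ref{L:sparse} is inspired by the random covering argument of Shepp \cite{Shepp}. Lemma~\ref{L:LP} adapts the surface tension argument of Lebowitz and Pfister \cite{LP}, which is also used in \cite{Bo,GKPPS}. The renormalization in Section~\ref{S:free} refines those of \cite{NS,DGT}.

\subsection{Main results}

Consider spins $\sigma\in\{-1,1\}^{\Z}$ with formal Boltzmann weight $\exp\{\frac\beta2\sum_{u<v}J_{uv}\sigma_u\sigma_v\}$, where $J_{uv}=J_{|u-v|}$. The following is assumed throughout.

\begin{condition}\label{Cond}
$J_n>0$ for every $n\ge1$, and $n^2J_n\to1$ as $n\to\infty$.
\end{condition}

Let $\mu$ be the plus state, $M=M(\beta)=\mu(\sigma_0)$ and $\beta_c=\inf\{\beta:M(\beta)>0\}$. We fix $\beta>\beta_c$ and put
\[
a:=\beta M^2,\qquad \alpha:=2a-1 .
\]
Since $M$ is nondecreasing in $\beta$, the bound of \cite{ACCN} gives $a>1$, and hence $\alpha>1$. Write $\sigma(V)=\sum_{u\in V}\sigma_u$. The rescaled deficit of magnetization is
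\[
Z_x(t):=\frac1{2Mx}\int_0^{xt}\big(M-\sigma_{\lceil u\rceil}\big)\,du,\qquad x>0,\ t\in\mathbb R .
\]
A droplet of the minus phase on $[xy,xz]$ should produce the profile $Z^{y,z}(t):=\int_0^t\mathbf 1_{[y,z]}(u)\,du$. We give droplets the intensity
\[
\Pi(dy,dz):=(z-y)^{-1-\alpha}\,dy\,dz,\qquad y<z .
\]
Our first theorem is a one-big-droplet principle with exact asymptotics.

\begin{theorem}\label{T:droplet}
For every $\beta>\beta_c$ there is a function $p$, regularly varying with index $1-\alpha$, with the following property. If $F$ is bounded and uniformly continuous on $C[0,1]$ and vanishes in a neighbourhood of $0$, then
\[
\lim_{x\to\infty}\frac{\mu\big(F(Z_x)\big)}{p(x)}=\int F(Z^{y,z})\,\Pi(dy,dz).
\]
\end{theorem}

The function $p$ is defined in \eqref{defp}. The theorem describes phase separation at every temperature below the critical one. In contrast with the Wulff picture, the droplet sticks to an end of the observed interval with a probability strictly between $0$ and $1$.

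\begin{corollary}\label{C:sep}
Let $m\in(-M,M)$ and $v=(M-m)/(2M)$.
\begin{enumerate}
\item[\rm(1)] As $L\to\infty$, we have $\mu\big(\sigma([1,L])<mL\big)\sim T(v)\,p(L)$, where
\[
T(v):=\frac{(1-v)v^{-\alpha}}{\alpha}+\frac{v^{1-\alpha}}{\alpha(\alpha-1)} .
\]
\item[\rm(2)] Condition on $|\sigma([1,L])/L-m|\le\eps$. As $L\to\infty$ and then $\eps\to0$, the profile $Z_L$ converges in law in $C[0,1]$ to $Z^{y,y+v}$. Here $y$ takes each of the values $0$ and $1-v$ with probability $v/(2v+\alpha(1-v))$, and is otherwise uniform on $(0,1-v)$.
\end{enumerate}
\end{corollary}

We turn to typical fluctuations. Choose $b_L\to\infty$ with $Lp(b_L)/b_L\to1$, so that $b_L=L^{1/\alpha+o(1)}$. For $\alpha<2$, let $Y$ be the centered stable L\'evy process given by
\[
\bE\, e^{i\theta Y_t}=\exp\Big\{t\int_0^\infty\big(e^{i\theta w}-1-i\theta w\big)w^{-1-\alpha}\,dw\Big\}.
\]

\begin{theorem}\label{T:stable}
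If $\beta>\beta_c$ and $\beta M^2<3/2$, then as $L\to\infty$,
\[
\Big\{\frac1{2Mb_L}\sum_{u=1}^{\lfloor Lt\rfloor}(\sigma_u-M):t\ge0\Big\}\overset{\rm f.d.d.}{\longrightarrow}\{-Y_t:t\ge0\}.
\]
\end{theorem}

This regime is not empty. If $\beta\in(1,3/2)$, $J_n=n^{-2}$ for $n\ge2$ and $J_1$ is large, then $\beta>\beta_c$ by \cite{IN,DGT}, while $\beta M^2\le\beta<3/2$. The correct normalization is not the standard deviation. By Theorem~\ref{T:droplet}, the latter is at least $L^{(3-\alpha)/2+o(1)}$, which is much larger than $b_L$.

The last result shows that the threshold $3/2$ is sharp.

\begin{theorem}\label{T:gauss}
If $\beta M^2>3/2$, then $\chi:=\sum_{u\in\Z}(\mu(\sigma_0\sigma_u)-M^2)$ is finite, and $(\chi L)^{-1/2}\sum_{u\le Lt}(\sigma_u-M)$, with the sum starting at $u=1$, converges weakly to standard Brownian motion.
\end{theorem}

We do not treat the critical point, nor the fluctuations at the single temperature where $\beta M^2=3/2$, although Theorem~\ref{T:droplet} covers the latter. We also do not identify the slowly varying factor in $p$.

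\smallskip
{\it\textbf{Organization of this paper.}} Section~\ref{S:pre} introduces two cluster representations. Section~\ref{S:droplet} proves Theorem~\ref{T:droplet} and its corollary. Sections~\ref{S:stable} and~\ref{S:gauss} derive the stable and the Gaussian limits.

\smallskip
{\it\textbf{Notation.}} Intervals of sites are understood as subsets of $\Z$, and $J(V,V')=\sum_{u\in V,v\in V'}J_{uv}$. The positive constants $c,C$ may change at each occurrence. We use Potter's bounds and Karamata's theorem \cite{BGT} without further mention.

\section{Preliminaries}\label{S:pre}
\setcounter{equation}{0}

We refer to \cite{Ge,Gr} for the standard facts on Gibbs states and random-cluster measures recalled here.

\subsection{Spins and random clusters}

The state $\mu$ is translation invariant, tail trivial and positively associated. The map $\beta\mapsto M(\beta)$ is continuous on $(\beta_c,\infty)$ by \cite[Corollary~1]{Ra}. Let $\sigma^V$ be $\sigma$ with the spins in a finite set $V$ reversed. The DLR equations give, for every event $E$,
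\begin{equation}\label{flip}
\mu(\sigma^V\in E)=\mu\big(e^{-\beta\cH_V};E\big),\qquad \cH_V:=\sum_{u\in V,\,v\notin V}J_{uv}\sigma_u\sigma_v .
\end{equation}
We also need Lebowitz's inequality \cite{Le}. If two finite systems have the same ferromagnetic couplings and have external fields with $|h'_u|\le h_u$, then $|\langle\sigma_u\rangle'|\le\langle\sigma_u\rangle$ and
\begin{equation}\label{leb}
\langle\sigma_u\sigma_v\rangle-\langle\sigma_u\sigma_v\rangle'\ge\big|\langle\sigma_u\rangle\langle\sigma_v\rangle'-\langle\sigma_v\rangle\langle\sigma_u\rangle'\big| .
\end{equation}

Let $\mu^0_W$ and $\mu_W^+$ be the free and plus measures in an interval $W$. Let $\phi^0_W$, $\phi^1_W$ and $\phi$ be the free, wired and infinite-volume wired random-cluster measures, with cluster weight $2$ and edge parameters $1-e^{-\beta J_{uv}}$. In the Edwards--Sokal coupling, finite clusters receive independent fair signs, while infinite clusters, or the wired exterior, receive the sign $+$. We use two comparisons.
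\begin{itemize}
\item[(F1)] Under $\phi$, or under $\phi^0_W$ with $W\supset Q$, the edges inside $Q$ dominate $\phi^0_Q$ conditionally on all other edges.
\item[(F2)] For $\beta'<\beta$, the measure $\phi^0_{W,\beta}$ dominates the union of a sample of $\phi^0_{W,\beta'}$ and an independent percolation with parameters $1-e^{-(\beta-\beta')J_{uv}/2}$.
\end{itemize}
To see (F2), note that an edge is closed with conditional probability $e^{-\beta J}$ or $2/(1+e^{\beta J})$. Each of these is at most $e^{-(\beta-\beta')J/2}$ times its value at $\beta'$, so the heat-bath dynamics can be coupled monotonically.

Upward deviations are exponentially rare. For every $\eta>0$ and every sufficiently long interval $H$, under $\mu$ or under $\mu_W^0$ with $W\supset H$,
\begin{equation}\label{upper}
\text{the event }\ |\sigma(H)|\ge(M+\eta)|H|\ \text{ has probability at most }e^{-c|H|}.
\end{equation}
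Indeed, split $H$ into intervals $Q$ of a fixed length so large that $\mu_Q^+(\sigma(Q))\le(M+\eta/2)|Q|$. Given all other spins, those in $Q$ are dominated by $\mu_Q^+$, so Azuma's inequality applies. The lower tail is handled in the same way with minus boundary conditions.

Call $H$ \emph{$\eta$-crowded} if some two clusters together contain more than $(M+\eta)|H|$ of its sites. Given this, with probability at least $1/8$ both clusters are plus and the remaining spins of $H$ have a nonnegative sum. By \eqref{upper}, $H$ is therefore crowded with probability at most $8e^{-c|H|}$.

An interval $Q$ is \emph{$m$-good} if the edges inside $Q$ form a cluster of at least $m|Q|$ sites, called its \emph{giant}. Otherwise $Q$ is \emph{bad}. Suppose that $H_1,H_2,\dots$ are consecutive intervals of length $h$, called \emph{cells}, and let $Q_k=H_k\cup H_{k+1}$ be the corresponding \emph{blocks}. Let $\eta<M/11$ and $m\ge M-2\eta$. Counting sites gives:
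\begin{itemize}
\item[(F3)] If no cell is $\eta$-crowded, the giant of an $m$-good block has at least $(M-5\eta)h$ sites in each of its two cells, and the giants of consecutive $m$-good blocks intersect.
\end{itemize}

\subsection{Disagreement clusters}

Let $\sigma,\sigma'$ be independent with law $\mu$, and put $s=(\sigma+\sigma')/2$ and $\tau=(\sigma-\sigma')/2$. Then $\sigma_u\sigma_v+\sigma'_u\sigma'_v=2(s_us_v+\tau_u\tau_v)$. Given the spins, open each edge $uv$ with $\tau_u=\tau_v\ne0$ independently with probability $1-e^{-2\beta J_{uv}}$. The resulting clusters of $\{\tau\ne0\}$ are called \emph{D-clusters}. We write $\bP$ for the joint law and $\bP_*$ for the law given the spins. A closed edge with $\tau_u\tau_v\ne0$ has weight $e^{-\beta J_{uv}}$ for either value of $\tau_u\tau_v$. Hence exchanging $\sigma$ and $\sigma'$ on a finite D-cluster preserves $\bP$.

Under $\bP_*$ the edges are independent, and $uv$ is open with probability $1-e^{-w_{uv}}$, where $w_{uv}\le B|u-v|^{-2}$ and $B=2\beta\sup_n n^2J_n$. Fix a set $U\subset[-R,R]$. For $r\ge R$, let $S_r$ consist of $U$ and the sites joined to $U$ by open edges inside $[-r,r]$. Let $A_r$ be the event that an open edge leads from $S_r$ out of $[-r,r]$, and put
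\[
\pi(r):=\bP_*(A_r),\qquad q(r):=\bP_*(|S_r|>\delta r).
\]
The next lemma says that a sparse cluster is unlikely to cross a scale.

\begin{lemma}\label{L:sparse}
For every $\eps>0$ and all sufficiently small $\delta$, depending only on $\eps$ and $B$, we have for all integers $R\ge1$ and all $U\subset[-R,R]$,
\[
\pi(4R)\le\eps\,\pi(R)+q(4R)+2B\,\bE_*|S_R|/R .
\]
\end{lemma}

\begin{proof}
Let $E=\{S_{2R}\not\subset[-R,R]\}\subset A_R$. On $A_{4R}\setminus E$ there is an open edge from $S_R$ to the complement of $[-2R,2R]$. This has probability at most $2B\bE_*|S_R|/R$. It remains to bound $\bP_*(E\cap A_{4R})$.

Fix a small $\lambda>0$. Call an integer $z\in(2R,4R]$ \emph{regular} if $\#\{u\in S_z:|u|>z-m\}\le\lambda m$ for all $m\ge1$. Given the edges inside $[-z,z]$, the event $A_z^c$ has probability $e^{-W_z}$, where
\[
W_z=\sum_{u\in S_z,\ |v|>z}w_{uv}\le\sum_{u\in S_z}\frac{4B}{z+1-|u|}.
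\]
Therefore
\begin{equation}\label{comp}
\bP_*(E,\ z\text{ regular})=\bE_*\big[e^{W_z};\,E\cap A_z^c,\ z\text{ regular}\big].
\end{equation}
On $A_z^c$ we have $S_z=S_{4R}$, and $A_{4R}$ fails. Let $d$ be the larger of $2R+1$ and $\max_{u\in S_{4R}}|u|$, and let $n=z-d+1\in[1,2R]$. If $z$ is regular, summation by parts gives $W_z\le4B\lambda\log(17R/n)$. Hence the average over $z$ of the right side of \eqref{comp} is at most
\[
\bP_*(E\setminus A_{4R})\cdot\frac1{2R}\sum_{n=1}^{2R}\Big(\frac{17R}n\Big)^{4B\lambda}\le\Big(1+\frac\eps2\Big)\bP_*(E\setminus A_{4R}),
\]
provided that $\lambda$ is small enough.

Each irregular $z$ has an interval $(z-m,z]$ that contains $|u|$ for more than $\lambda m$ sites $u\in S_{4R}$. Choosing such intervals greedily from the right shows that at most $|S_{4R}|/\lambda$ values of $z$ are irregular. So the average of the left side of \eqref{comp} is at least $(1-2\delta/\lambda)\bP_*(E)-q(4R)$. For $\delta\le\eps\lambda/4$ we obtain $\bP_*(E\cap A_{4R})\le\eps\bP_*(E)+q(4R)$.
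\end{proof}

Take $U=\{0\}$, and perform the construction in a finite volume with plus boundary conditions. There all D-clusters are finite and carry independent fair signs. If one of them has more than $\delta r$ sites in $[-r,r]$, then $|\tau([-r,r])|\ge\delta r$ with conditional probability at least $1/2$. The events $\{|S_r|>\delta r\}$ and $\{|\tau([-r,r])|\ge\delta r\}$ are local, so in the limit we get, for $\delta r\ge1$,
\begin{equation}\label{qbound}
\bE q(r)\le4\mu\big(|\sigma([-r,r])-M(2r+1)|\ge\delta r\big).
\end{equation}
The right side tends to $0$ for every $\delta>0$, by ergodicity. Thus $\bE|S_r|=o(r)$, and Lemma~\ref{L:sparse} gives $\bE\pi(r)\to0$. Consequently:
\begin{itemize}
\item[(F4)] Under $\bP$ all D-clusters are finite. Given $s$ and the open edges, their signs are independent and fair.
\end{itemize}

\section{Proofs of Theorem~\ref{T:droplet} and Corollary~\ref{C:sep}}\label{S:droplet}
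\setcounter{equation}{0}

We first show that a deviation has exactly two domain walls. We then compute how its probability depends on their positions. The following bound on the cost of one wall is proved in Section~\ref{S:free}.

\begin{proposition}\label{P:free}
For every $\delta>0$, the $\phi^0_{[1,L]}$-probability that $[1,L]$ is not $(M-\delta)$-good is at most $L^{1-a+o(1)}$.
\end{proposition}

Let $x$ be large. Fix small $\delta,\eps_0>0$ and a large $A$. Put $h=\lfloor\eps_0x\rfloor$ and use the cells $[jh,(j+1)h)$, $j\in\Z$. A cell $H$ is \emph{$\delta$-plus} if $|\sigma(H)/h-M|\le\delta$, and \emph{$\delta$-minus} if $|\sigma(H)/h+M|\le\delta$. The cells meeting $[-Ax,Ax]$ form the \emph{window}. Let $\cR$ be the event that two pairs of consecutive cells can be deleted from the window so that each of the remaining runs, of which there are at most three, is entirely $\delta$-plus or entirely $\delta$-minus.

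\begin{lemma}\label{L:structure}
We have $\mu(\cR^c)\le x^{3(1-a)+o(1)}$.
\end{lemma}

\begin{proof}
Let $\eta=\min(\delta,M)/20$, and say that a block is good if it is $(M-\eta)$-good. The number of cells is bounded. By (F1) and Proposition~\ref{P:free}, three disjoint bad blocks occur with probability at most $x^{3(1-a)+o(1)}$. Otherwise, the indices of the bad blocks are covered by two pairs of consecutive integers, and we delete the cells with these indices. Outside the exponentially rare event that some cell is crowded, (F3) shows that each remaining run meets a single cluster in at least $(M-5\eta)h$ sites per cell.

Let $H$ be such a cell. Since $\cR$ is invariant under the global flip, we may treat the union of the infinite clusters as one cluster with a fair sign. Then $\sigma(H)=\pm(n+X)$, where $\pm$ is the sign of the large cluster, $n\ge(M-5\eta)h$, and $X$ is conditionally symmetric. If $|n+X-Mh|>\delta h$, then $n+X$ or $n-X$ exceeds $(M+\delta/2)h$. By \eqref{upper} this has probability at most $e^{-ch}$.
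\end{proof}

We normalize by the event
\[
\cE(x):=\big\{\sigma((-x,0])>0,\ \sigma((0,x])<0,\ \sigma((x,2x])>0\big\}.
\]
The droplets that produce it form the set $B_0=\{(y,z):y>-\frac12,\ z<\frac32,\ z\wedge1-y\vee0>\frac12\}$, and we define
\begin{equation}\label{defp}
p(x):=\mu(\cE(x))/\Pi(B_0).
\end{equation}

\begin{lemma}\label{L:lower}
We have $p(x)\ge x^{2(1-a)-o(1)}$. In particular, $\mu(\cR^c)=o(p(x))$.
\end{lemma}

\begin{proof}
Take integers $y\in[0,x/8]$ and $z\in[7x/8,x]$, and let $V=(y,z]$. Then $J(V,V^c)=(2+o(1))\log x$. If two edges are sampled independently from $V\times V^c$ with weights $J_{uv}$, the mutual distances of their four endpoints tend to infinity in probability. By tail triviality, $\cH_V/\log x\to2M^2$ in $L^2(\mu)$, uniformly in $y$ and $z$.

Fix $\eps>0$. Let $E_{y,z}$ be the event that
\begin{itemize}
\item $\beta\cH_V\le(2a+\eps)\log x$ and $\sup_{|t|\le2}|Z_x(t)|\le1/100$;
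\item for every $n\ge n_0$, the spin sums over $(y-n,y]$, $(y,y+n]$, $(z-n,z]$ and $(z,z+n]$ are positive.
\end{itemize}
By the ergodic theorem we can fix $n_0$ so that $\mu(E_{y,z})\ge1/2$ for large $x$. The event $E'_{y,z}=\{\sigma^V\in E_{y,z}\}$ is contained in $\cE(x)$. By \eqref{flip}, it has probability at least $x^{-2a-\eps}/2$.

If $y'\ge y+n_0$, the sum over $(y,y']$ is negative on $E'_{y,z}$ and positive on $E'_{y',z'}$. The same argument applies to the right endpoints. So a configuration belongs to at most $n_0^2$ of these events, and $\mu(\cE(x))\ge cx^{2-2a-\eps}$.
\end{proof}

For $y\in h\Z$, call $[y-2h,y+2h)$ the \emph{core} of $y$. For $y<z$ in $h\Z$, let $\cD(y,z)=\cD(y,z;\delta,A)$ be the following event.
\begin{itemize}
\item The first cell of the window with a negative sum starts at $y$, and the last one ends at $z$.
\item Each cell of the window outside the two cores is $\delta$-minus if it lies in $[y,z)$, and $\delta$-plus otherwise.
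\end{itemize}
These events are disjoint. If $\cR$ holds with three runs of signs $+,-,+$, then one of them occurs, and the deleted cells lie in its cores. On $\cD(y,z)$, the profile $Z_x$ differs from $Z^{y/x,z/x}$ by $O(\delta+\eps_0)$ on bounded sets. We call $(y,z)$ \emph{$\Lambda$-admissible} if $|y|,|z|\le\Lambda x$ and $z-y\ge x/\Lambda$.

\begin{proposition}\label{P:intensity}
Let $\Lambda\ge10$ and $\eta>0$. If $A$ is large enough and $\delta,\eps_0$ are small enough, then for all large $x$ and all $\Lambda$-admissible pairs,
\[
\Big|\frac{\mu(\cD(y,z))}{p(x)\,\eps_0^2\,((z-y)/x)^{-1-\alpha}}-1\Big|\le\eta .
\]
Moreover, $p$ is regularly varying with index $1-\alpha$.
\end{proposition}

\begin{proof}
It suffices to obtain the bound with $C\eta$ in place of $\eta$, for small $\eta$. Let $\delta_*\le\eta$ be a value allowed by Lemma~\ref{L:sparse} for $\eps=\eta$. Put $R=\lfloor x/(8\Lambda)\rfloor$, and let $r$ be a multiple of $h$ in $[\delta_*R/8,\delta_*R/4]$, which exists for small $\eps_0$. Put $A'=A-3\Lambda$. For a set $N\subset h\Z$, let $\cC(N;\delta,A)$ be the event that all cells of the window outside the cores of the points of $N$ are $\delta$-plus.

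\smallskip
\textbf{Step 1: removing the droplet.} Apply \eqref{flip} with $V=[y,z)$. This gives
\[
\mu(\cD(y,z;\delta,A))=\mu\big(f_yg_ze^{-\beta\cH_V};\cC(y,z;\delta,A)\big),
\]
where $f_y$ and $g_z$ are translates of fixed indicator functions of the spins in the cores. Split $\cH_V=\cH_y+\cH_z+\cH^{\rm far}$, where
\[
\cH_y:=\sum_{y-r\le u<y\le v<y+r}J_{uv}\sigma_u\sigma_v
\]
and $\cH_z$ is defined in the same way.

The edges in $\cH^{\rm far}$ have length at least $r$ and total weight $2\log(2(z-y)/r)+o(1)$. Those that leave the window have weight $O(\Lambda/A)$, and those that touch a core have weight $O(h/r)$. On each remaining pair of cells, $J$ is constant up to a factor $1+O(h/r)+o(1)$. The ratio $(z-y)/r$ is bounded in terms of $\Lambda$ and $\eta$. So if $A$ is large and $\delta,\eps_0$ are small, then
\[
\big|\beta\cH^{\rm far}-2a\log(2(z-y)/r)\big|\le\eta\qquad\text{on }\cC(y,z;9\delta,A').
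\]
Put $F_y=f_ye^{-\beta\cH_y}$, $G_z=g_ze^{-\beta\cH_z}$ and $\Phi(y,z;\delta,A)=\mu(F_yG_z;\cC(y,z;\delta,A))$. We have shown that
\begin{equation}\label{step1}
e^{-\eta}\le\frac{\mu(\cD(y,z;\delta,A))}{(2(z-y)/r)^{-1-\alpha}\,\Phi(y,z;\delta,A)}\le e^{\eta},
\end{equation}
and likewise with $(9\delta,A')$ in place of $(\delta,A)$. Note that $0\le F_y,G_z\le x^C$. The function $F_y$ depends only on the spins in $U_y=[y-r,y+r)$, and $G_z$ only on those in $U_z$.

\smallskip
\textbf{Step 2: separating the walls.} Take two copies $\sigma,\sigma'$, and let $\cS$ be the union of $U_z$ and the D-clusters that meet it. Let $w(\sigma,\sigma')\in[0,x^C]$ be a weight that vanishes unless both copies belong to $\cC(y,z;3\delta,A')$. We claim that
\begin{equation}\label{sep}
\bE[w;\,\cS\cap U_y\ne\emptyset]\le C\eta\,\bE[w]+e^{-x^{1/3}} .
\end{equation}

Let $H$ be a cell that meets $[z-4R,z+4R]$ and lies outside $U_z$. On $\{w>0\}$ we have $s(H)\ge(M-3\delta)h$. A D-cluster that meets both $U_z$ and $H$ has an open edge leaving $U_z$. The number of such edges is dominated by a Poisson variable with mean $C\log x$, so it exceeds $\sqrt x$ with probability at most $e^{-\sqrt x}$.

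Suppose that there are at most $\sqrt x$ such edges, that $s(H)\ge(M-3\delta)h$, and that $|\cS\cap H|\ge4\delta h$. These conditions depend only on $s$ and the edges. By (F4), with conditional probability at least $2^{-\sqrt x-1}$ all D-clusters meeting both sets are positive and the others have a nonnegative sum in $H$. In that case $\sigma(H)\ge(M+\delta)h$. By \eqref{upper}, the supposed event has probability at most $2^{\sqrt x+1}e^{-ch}$.

Thus, for small $\delta$ and $\eps_0$, the event $\mathcal B=\{|\cS\cap[z-4R,z+4R]|>\delta_*R\}$ satisfies $\bP(\mathcal B,\,w>0)\le Ce^{-\sqrt x}$. The set $U_y$ lies outside $[z-4R,z+4R]$. Lemma~\ref{L:sparse}, centered at $z$ and with $U=U_z$, now gives
\[
\bP_*(\cS\cap U_y\neq\emptyset)\le C\eta+C\bP_*(\mathcal B).
\]
Multiplying by $w$ and taking expectations proves \eqref{sep}.

\smallskip
\textbf{Step 3: exchanging one wall.} Exchanging the two copies on $\cS$ preserves $\bP$, by (F4). If $\cS\cap U_y=\emptyset$, it exchanges them throughout $U_z$ and changes nothing in $U_y$. It also preserves $\sigma(H)+\sigma'(H)$ for every cell $H$. By \eqref{upper}, after the exchange both sums are at most $(M+\delta)h$ in every cell of the window, except with probability $Ce^{-ch}$. Outside this exception, a cell that was $\delta$-plus in both copies is afterwards $3\delta$-plus in both. Similarly, $3\delta$-plus cells become $9\delta$-plus.

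Put $\Psi_y(A)=\mu(F_y;\cC(y;3\delta,A))$ and $\Psi'_z(A)=\mu(G_z;\cC(z;3\delta,A))$. Apply \eqref{sep} and the exchange to the weight
\[
w=F_y(\sigma)G_z(\sigma)\mathbf 1\{\sigma\in\cC(y,z;\delta,A),\ \sigma'\in\cC(\emptyset;\delta,A)\}.
\]
The exchange moves the factor $G_z$ to the second copy. Since $\mu(\cC(\emptyset;\delta,A))\to1$, we obtain
\[
(1-C\eta)\,\Phi(y,z;\delta,A)\le\Psi_y(A)\Psi'_z(A)+2e^{-x^{1/3}} .
\]
Now let $(y',z')$ be another admissible pair. Translation invariance gives $\Psi_y(A)\le\Psi_{y'}(A')$ and $\Psi'_z(A)\le\Psi'_{z'}(A')$. Apply \eqref{sep} and the exchange at $(y',z')$ to
\[
w=F_{y'}(\sigma)G_{z'}(\sigma')\mathbf 1\{\sigma\in\cC(y';3\delta,A'),\ \sigma'\in\cC(z';3\delta,A')\}.
\]
This time both factors end up in the first copy, and
\[
(1-C\eta)\,\Psi_{y'}(A')\Psi'_{z'}(A')\le\Phi(y',z';9\delta,A')+2e^{-x^{1/3}} .
\]

\smallskip
\textbf{Step 4: normalization.} On $\cR\cap\cD(y',z';9\delta,A')$ there are three runs, of signs $+,-,+$, so $\cD(y',z';\delta,A)$ holds. Combining this with Lemma~\ref{L:lower}, \eqref{step1} and Step~3, we find that for any two admissible pairs,
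\[
\Big(\frac{z-y}x\Big)^{1+\alpha}\mu(\cD(y,z))\le(1+C\eta)\Big(\frac{z'-y'}x\Big)^{1+\alpha}\mu(\cD(y',z'))+o(p(x)).
\]
Hence there is a number $c_x$ such that, for all admissible pairs,
\[
\mu(\cD(y,z))=(1+O(\eta))\,c_x\,\eps_0^2\,((z-y)/x)^{-1-\alpha}+o(p(x)).
\]
The number of admissible pairs is bounded as $x\to\infty$.

On $\cR\cap\cE(x)$ the runs have signs $+,-,+$. So some $\cD(y,z)$ holds, with $(y,z)/x$ within distance $O(\delta+\eps_0)$ of $B_0$. Conversely, $\cD(y,z)\subset\cE(x)$ if $(y,z)/x$ lies in $B_0$ at distance more than $C(\delta+\eps_0)$ from its boundary. Summing over the pairs gives
\[
\mu(\cE(x))=(1+O(\eta))\,c_x\Pi(B_0)+o(p(x)).
\]
Thus $c_x=(1+O(\eta))p(x)$, which is the first assertion.

For fixed $\lambda>0$ and large $\Lambda$, the same summation applies to $\cE(\lambda x)$ and $\lambda B_0$. Since $\Pi(\lambda B_0)=\lambda^{1-\alpha}\Pi(B_0)$, we get $p(\lambda x)/p(x)\to\lambda^{1-\alpha}$.
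\end{proof}

\noindent\textbf{\textit{Proof of Theorem~\ref{T:droplet}.}}
It remains to control droplets much longer than $x$. Let $\cK(x)$ be the event that some subinterval of $[-x,x]$ of length at least $x/10$ has a negative spin sum. By the ergodic theorem, $\mu(\cK(x))\to0$.

Fix $\eta_0>0$, and let $\mathcal G=\{\sup_{|t|\le1}|Z_x(t)|\ge\eta_0\}$. Take $\Lambda\ge10+4/\eta_0$, $A\ge\Lambda$, and $\delta,\eps_0$ small. On $\mathcal G\cap\cR$, minus runs cover at least $3\eta_0x/4$ sites of $[-x,x]$. If $\cK(\Lambda x)$ fails, a minus run that meets $[-x,x]$ must lie in $[-\Lambda x/2,\Lambda x/2]$. It is then the middle run, and the other two runs are plus. Therefore
\begin{equation}\label{cover}
\mathcal G\cap\cR\subset\cK(\Lambda x)\cup\bigcup\cD(y,z),
\end{equation}
where the union is over admissible pairs for which $[y/x,z/x]\cap[-1,1]$ has length at least $\eta_0/2$. Since $\alpha>1$, the set of all intervals with this overlap has finite $\Pi$-measure.

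For $\eta_0=1/40$ we have $\cK(x)\subset\mathcal G$. So for one fixed $\Lambda$ and all large $x$, Proposition~\ref{P:intensity} and Lemma~\ref{L:lower} give
\[
\mu(\cK(x))\le Cp(x)+\mu(\cK(\Lambda x)).
\]
Iterating and using regular variation, we get $\mu(\cK(x))\le C\sum_{k\ge0}p(\Lambda^kx)\le Cp(x)$. Hence, for every $\Lambda$,
\[
\limsup_{x\to\infty}\mu(\cK(\Lambda x))/p(x)\le C\Lambda^{1-\alpha}.
\]

Now choose $\eta_0$ so that $F$ vanishes on the ball of radius $2\eta_0$. By \eqref{cover}, Proposition~\ref{P:intensity} and the uniform continuity of $F$, the ratio $\mu(F(Z_x))/p(x)$ is a Riemann sum for the integral of $F(Z^{y,z})$ against $\Pi$ over the admissible region, up to two errors. One is $O(\Lambda^{1-\alpha})$, and the other vanishes with $\eta$, $\delta$ and $\eps_0$. Let first $x\to\infty$, then $\eta,\delta,\eps_0\to0$, and finally $\Lambda\to\infty$.\hfill$\Box$

\medskip
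\noindent\textbf{\textit{Proof of Corollary~\ref{C:sep}.}}
Under $\Pi$, the overlap $Z^{y,z}(1)$ has a density on $(0,1)$. At the value $v$, intervals inside $[0,1]$ contribute $(1-v)v^{-1-\alpha}$, with a uniformly distributed position. Intervals covering a given endpoint contribute $\int_0^\infty(v+u)^{-1-\alpha}du=v^{-\alpha}/\alpha$. Intervals covering all of $[0,1]$ have mass $1/(\alpha(\alpha-1))$. Hence $\Pi(Z^{y,z}(1)>v)=T(v)$. Both assertions follow from Theorem~\ref{T:droplet}, since the events involved have $\Pi$-null boundaries.\hfill$\Box$

\subsection{Proof of Proposition~\ref{P:free}}\label{S:free}

We prove a polynomial bound with some exponent in infinite volume, transfer it to free boundary conditions, and then sharpen the exponent by renormalization. Let $I$ be the union of the infinite clusters under $\phi$.

\begin{lemma}\label{L:LP}
For every $\beta>\beta_c$ and $\delta>0$ there is $\kappa>0$ such that $\phi(|I\cap[1,\ell]|\le(M-\delta)\ell)\le\ell^{-\kappa}$ for all large $\ell$.
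\end{lemma}

\begin{proof}
Let $H=[1,\ell]$, and assume that $\delta<M$. With conditional probability at least $1/2$ we have $\sigma(H)\le|I\cap H|$. So it suffices to bound $\mu(\sigma(H)\le(M-\delta)\ell)$.

Put $\eta=\delta/10$. Choose $\beta_1\in(\beta_c,\beta)$ with $M_1:=M(\beta_1)\ge M-\eta$, and put $\eps=(\beta-\beta_1)/2$. Let $g=\lambda\ell^{-1}\log\ell$, with $\lambda>0$ to be chosen. For $t\in[0,1]$, let $\mathcal Z_\pm(t)$ be the partition function in a large interval $W$ with plus boundary conditions, inverse temperature $\beta_1+2\eps t$, and an additional field $\pm tg$ on $H$. Let $m_u\ge M_1$ and $m_u'$ be the two magnetizations. Then $f_u=m_u'/m_u$ lies in $[-1,1]$ and equals $1$ outside $W$. Put $T_y=\{u:f_u<y\}$. By \eqref{leb},
\begin{align*}
\frac d{dt}\log\frac{\mathcal Z_+}{\mathcal Z_-}&\ge gM_1\sum_{u\in H}(1+f_u)+\eps M_1^2\sum_{u<v}J_{uv}|f_u-f_v|\\
&=\int_{-1}^1\Big(gM_1|H\setminus T_y|+\eps M_1^2J(T_y,T_y^c)\Big)\,dy .
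\end{align*}

Every finite nonempty set $T$ satisfies $J(T,T^c)\ge c\log|T|$. Indeed, its $i$th largest point sends weight at least $c\sum_{n\ge i}n^{-2}$ to $T^c$. Take $\lambda=c\eps M_1/2$. Distinguishing whether $|T_y\cap H|\le\eta\ell$ or not, we see that the integrand is at least $(1-\eta)M_1\lambda\log\ell$.

Now integrate in $t$, use $\mathcal Z_+(0)=\mathcal Z_-(0)$, and let $W\uparrow\Z$. Together with \eqref{upper}, this gives
\[
\mu(e^{-g\sigma(H)})\le\ell^{-2(1-\eta)M_1\lambda}\,\mu(e^{g\sigma(H)})\le2\ell^{\lambda(M+\eta-2(1-\eta)M_1)} .
\]
Markov's inequality yields $\mu(\sigma(H)\le(M-\delta)\ell)\le2\ell^{\lambda(5\eta-\delta)}=2\ell^{-\lambda\delta/2}$.
\end{proof}

\begin{lemma}\label{L:seed}
For every $\delta>0$, the interval $W=[1,L]$ is $(M-\delta)$-good with $\phi_W^0$-probability tending to $1$.
\end{lemma}

\begin{proof}
Let $\eta<\min(\delta,M)/7$. Choose $\beta_c<\beta_1<\beta_2<\beta$ with $M(\beta_1)\ge M-\eta$. The logarithms of the plus and free partition functions in $W$ differ by at most $C\log L$. Differentiating this difference in the inverse temperature, we find $\beta'\in[\beta_1,\beta_2]$ at which
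\begin{equation}\label{deficit}
\sum_{u,v\in W}J_{uv}\big(\mu^+_W(\sigma_u\sigma_v)-\mu^0_W(\sigma_u\sigma_v)\big)\le C\log L .
\end{equation}
At $\beta'$, couple the free and wired configurations so that $\omega^0\le\omega^1$. Let $X$ be the set of sites joined to the exterior in $\omega^1$. The bracket in \eqref{deficit} bounds the probability that $u,v\in X$ and that $u,v$ are not joined in $\omega^0$.

For dyadic $\ell$, consider the cells of length $\ell/2$ and the blocks of length $\ell$ in $W$. Call a block $Q$ \emph{defective} if no cluster of $\omega^0$ contains all but $\eta\ell$ sites of $X\cap Q$. Such a block contains more than $\eta^2\ell^2$ ordered pairs of sites of $X$ that are not joined in $\omega^0$. We have $\sum_{\ell}\sum_{Q\ni u,v}\ell^{-2}\le CJ_{uv}$. So by \eqref{deficit}, the expected number of defective blocks, summed over all dyadic $\ell$, is at most $C\log L$. Hence, for each $\theta>0$, there is a dyadic $\ell\in[L^{1-2\theta},L^{1-\theta}]$ for which this expectation is bounded by a constant $C_\theta$.

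Take $\kappa$ from Lemma~\ref{L:LP} at $\beta_1$, with $\eta$ in place of $\delta$, and fix $\theta$ with $2\theta<\kappa(1-2\theta)$. The set $X$ dominates $I\cap W$ taken at $\beta_1$. So, with probability at least $1-C_\theta/N-o(1)$, there are at most $N$ defective blocks, and every cell contains at least $(M-2\eta)\ell/2$ sites of $X$.

On this event, the main clusters of two consecutive non-defective blocks coincide, because $(M-2\eta)/2>2\eta$. Call the union of a maximal run of non-defective blocks a \emph{stretch}. There are at most $N+1$ stretches. Each has a cluster of $\omega^0$ that occupies a fraction at least $M-4\eta$ of each of its cells.

Put $r_j=\ell L^{j\theta/(N+3)}$. For some $j\le N+1$, no stretch has length in $[r_j,r_{j+1})$. The stretches of length at least $r_{j+1}$ cover all but $CNr_j=o(L)$ sites. For two consecutive such stretches, the total coupling between their clusters is at least $c\log(r_{j+1}/(CNr_j))$, which tends to infinity. The additional edges in (F2) therefore join all these clusters, with probability $1-o(1)$. This produces a cluster of at least $(M-4\eta-o(1))L$ sites. Finally let $N\to\infty$.
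\end{proof}

\noindent\textbf{\textit{Proof of Proposition~\ref{P:free}.}}
Let $\eta<\min(\delta/3,M/11)$ be so small that $a':=\beta(1-\eta)(M-5\eta)^2>1$. For a large integer $N_0$ and a large even $\ell_0$, put
\[
N_k=2^kN_0,\qquad \ell_{k+1}=N_k\ell_k,\qquad \eta_k=\frac{\eta}{(k+2)^2},\qquad m_0=M-\eta,\qquad m_{k+1}=m_k-\eta_k .
\]
Then $m_k\ge M-2\eta$. Let $u_k$ be the $\phi^0_{[1,\ell_k]}$-probability that $[1,\ell_k]$ is not $m_k$-good. We claim that
\begin{equation}\label{rec}
u_{k+1}\le C_*(\eta_kN_k)^{1-a'}u_k+4N_k^2u_k^2+16N_ke^{-c\ell_k},
\end{equation}
where $C_*\ge1$ does not depend on $k$, $N_0$ or $\ell_0$.

Split $[1,\ell_{k+1}]$ into $2N_k$ cells of length $h=\ell_k/2$, and say that a block is good if it is $m_k$-good. The last two terms in \eqref{rec} bound the probabilities of two disjoint bad blocks, by (F1), and of a crowded cell. Exclude both events. If all blocks are good, then (F3) shows that the whole interval is $m_k$-good.

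Otherwise let $Q_i$ be the first bad block, and put $d=\min(i,2N_k-i)$. Only $Q_i$ and $Q_{i+1}$ can be bad. By (F3), the two intervals on either side of $Q_i$ contain internally connected sets $V$ and $V'$ of at least $m_kh(i-2)$ and $m_kh(2N_k-i-2)$ sites, respectively. If $d\le\eta_kN_k$, the larger of them already has $m_{k+1}\ell_{k+1}$ sites.

If $d>\eta_kN_k$, their union is large enough, so failure requires every edge between $V$ and $V'$ to be closed. Each of the two sets has at least $(M-5\eta)h$ sites in each cell on its side. Choose them by a fixed rule, using only the edges inside the two intervals, and condition on all edges except those between $V$ and $V'$. Opening any of these edges lowers the number of clusters by at most one. So they are all closed with conditional probability at most
\[
2e^{-\beta J(V,V')}\le2\exp\Big\{-a'\sum_{j,j'=1}^{d-1}(j+j'+2)^{-2}\Big\}\le Cd^{-a'} .
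\]
By (F1), $Q_i$ is bad with probability at most $u_k$. Summing over $i$ proves \eqref{rec}.

Define $v_0=N_0^{-1-a'}/4$ and $v_{k+1}=3C_*(\eta_kN_k)^{1-a'}v_k$. Fix $N_0$ so large that $\eta_kN_k\ge10$ and $v_{k+1}\le2^{-1-a'}v_k$ for all $k$. Then $v_k\le N_k^{-1-a'}/4$, so that $4N_k^2v_k^2\le v_{k+1}/3$. Also $v_{k+1}\ge v_0\ell_{k+1}^{1-a'}$. Hence, for large $\ell_0$, the last term of \eqref{rec} is at most $v_{k+1}/3$ for all $k$. By Lemma~\ref{L:seed} we may also assume that $u_0\le v_0$. By induction, $u_k\le v_k$ for all $k$.

Since $\log\ell_k$ is of order $k^2$, we have $v_k=\ell_k^{1-a'+o(1)}$ and $N_k=\ell_k^{o(1)}$. Finally, let $\ell_{k+1}\le L<\ell_{k+2}$. The interval $[1,L]$ contains $L^{o(1)}$ blocks of length $\ell_k$. By (F1) and (F3), it is $(M-3\eta)$-good except with probability $L^{1-a'+o(1)}$. Letting $\eta\to0$ completes the proof.\hfill$\Box$

\section{Proof of Theorem~\ref{T:stable}}\label{S:stable}
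\setcounter{equation}{0}

We cut $[1,L]$ into intervals that are a large multiple of $b_L$ long. Theorem~\ref{T:droplet} gives the law of the large values in one interval, and the D-clusters control both the small values and the dependence between intervals. We start by iterating Lemma~\ref{L:sparse} with $U=\{0\}$.

\begin{lemma}\label{L:iterate}
For every $\eps>0$ there are $\delta,C>0$ such that, for all $k\ge0$,
\[
4^k\pi(4^k)+\bE_*|S_{4^k}|\le C\Gamma_k,\qquad \Gamma_k:=4^{\eps k}\Big(1+\sum_{j\le k}4^{(1-\eps)j}q(4^j)\Big).
\]
\end{lemma}

\begin{proof}
Write $y_k=4^k\pi(4^k)$, $e_k=\bE_*|S_{4^k}|$ and $q_k=q(4^k)$. Let $j$ be the smallest index with $S_{4^k}\subset[-4^j,4^j]$. Then $S_{4^k}=S_{4^j}$, and $A_{4^{j-1}}$ occurs if $j\ge1$. Hence
\[
e_k\le3+4\delta\sum_{j<k}y_j+3\sum_{j\le k}4^jq_j .
\]
Lemma~\ref{L:sparse}, with a parameter $\eps_1$ and $\delta\le\eps_1$, gives $y_{k+1}\le4\eps_1y_k+4^{k+1}q_{k+1}+8Be_k$. So $\Sigma_k=\sum_{j\le k}y_j$ satisfies
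\[
\Sigma_{k+1}\le(1+C\eps_1)\Sigma_k+C\Big(1+\sum_{j\le k+1}4^jq_j\Big).
\]
Choose $\eps_1$ with $1+C\eps_1\le4^\eps$ and iterate.
\end{proof}

By \eqref{qbound} and Theorem~\ref{T:droplet},
\begin{equation}\label{qp}
\bE q(r)\le Cp(r).
\end{equation}
Assume from now on that $\alpha<2$, and take $\eps<2-\alpha$. Then $\bE\Gamma_k\le C4^kp(4^k)$. Let $D_u$ be the D-cluster of $u$, which is empty if $\tau_u=0$. It follows that, for large $r$,
\begin{equation}\label{arm}
\bP(D_0\not\subset[-r,r])\le Cp(r),\qquad \bE\big[|D_0|\wedge r\big]\le Crp(r).
\end{equation}
Put $X_\ell=(2M)^{-1}\sum_{u=1}^\ell(M-\sigma_u)=\ell Z_\ell(1)$.

\begin{lemma}\label{L:small}
For all $\ell$ and all large $r$, we have $\mu(X_\ell^2\wedge r|X_\ell|)\le C\ell rp(r)$.
\end{lemma}

\begin{proof}
Let $g(u)=u^2$ for $|u|\le r$, and $g(u)=2r|u|-r^2$ otherwise. This function is convex and comparable to $u^2\wedge r|u|$. Since $X_\ell$ is centered, Jensen's inequality gives $\mu(g(X_\ell))\le\bE g(\tau([1,\ell])/M)$. By (F4), $\tau([1,\ell])$ is a sum of the numbers $n_D=|D\cap[1,\ell]|$ with independent signs. Bound the terms with $n_D\le r$ through their variance, and the others by the triangle inequality. This gives
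\[
\mu(g(X_\ell))\le C\,\bE\sum_Dn_D(n_D\wedge r)\le C\ell\,\bE\big[|D_0|\wedge r\big],
\]
and \eqref{arm} applies.
\end{proof}

\begin{lemma}\label{L:decouple}
Let $V'$ be an interval of length $\ell$, and let $V$ be a finite set to its left. Put $f=\exp(i\sum_V\theta_u\sigma_u)$ and $f'=\exp(i\sum_{V'}\theta_u\sigma_u)$, where $|\theta_u|\le\vartheta$. Then, for large $\ell$,
\[
|\mu(ff')-\mu(f)\mu(f')|\le C\vartheta\,\ell p(\ell).
\]
\end{lemma}

\begin{proof}
The difference equals $\bE[f(\sigma)f'(\sigma)-f(\sigma)f'(\sigma')]$. Let $c_D$ and $c'_D$ be the sums of $\theta_u$ over $D\cap V$ and $D\cap V'$. By (F4), the conditional expectation given $s$ and the edges has modulus
\[
\Big|\prod_D\cos(c_D+c_D')-\prod_D\cos(c_D-c_D')\Big|\le2\sum_D|\sin c_D\,\sin c_D'| .
\]
The right side is at most $2\vartheta\,\#\{v\in V':D_v\cap V\neq\emptyset\}$. By \eqref{arm}, its expectation is at most $C\vartheta\ell p(\ell)$.
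\end{proof}

\noindent\textbf{\textit{Proof of Theorem~\ref{T:stable}.}}
Write $b=b_L$. Fix $K\ge1$, and put $\ell=\lfloor Kb\rfloor$ and $\xi=X_\ell/b$. Then $(L/\ell)p(\ell)\to K^{-\alpha}$. Let $\psi_\theta(w)=e^{i\theta w}-1-i\theta w$, so that $\mu(e^{i\theta\xi})=1+\mu(\psi_\theta(\xi))$. By Lemma~\ref{L:small},
\[
\limsup_{L\to\infty}\frac L\ell\,\mu\big(|\psi_\theta(\xi)|;|\xi|\le\eps\big)\le C\eps^{2-\alpha}.
\]
Away from $0$, Theorem~\ref{T:droplet} applies to the bounded variable $\xi=(\ell/b)Z_\ell(1)$. Using a continuous cutoff and letting $\eps\to0$, we get
\[
\frac L\ell\,\mu(\psi_\theta(\xi))\to\Theta_K(\theta):=\int_0^K\psi_\theta'(w)\,K^{-\alpha}T(w/K)\,dw .
\]
We have $K^{-\alpha}T(w/K)\le Cw^{-\alpha}$, and this quantity tends to $w^{-\alpha}/\alpha$ as $K\to\infty$. By dominated convergence,
\[
\Theta_K(\theta)\to\Theta(\theta):=\int_0^\infty\psi_\theta(w)\,w^{-1-\alpha}\,dw .
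\]

Let $0=t_0<t_1<\dots<t_n$ and $\theta_1,\dots,\theta_n\in\mathbb R$. By Lemma~\ref{L:small}, the sum of $(\sigma_u-M)/b$ over at most $\ell$ consecutive sites tends to $0$ in probability. We may therefore round each $Lt_j$ to a multiple of $\ell$. Split off the resulting $O(L/\ell)$ intervals one at a time, using Lemma~\ref{L:decouple} with $\vartheta=C/b$. The total error is at most $C(L/b)p(\ell)$, which tends to $CK^{1-\alpha}$. Hence
\[
\limsup_{L\to\infty}\Big|\mu\Big(e^{i\sum_j\theta_j(X_{\lfloor Lt_j\rfloor}-X_{\lfloor Lt_{j-1}\rfloor})/b}\Big)-e^{\sum_j(t_j-t_{j-1})\Theta_K(\theta_j)}\Big|\le CK^{1-\alpha}.
\]
Letting $K\to\infty$ shows that the finite-dimensional distributions of $X_{\lfloor Lt\rfloor}/b$ converge to those of $Y$.\hfill$\Box$

\section{Proof of Theorem~\ref{T:gauss}}\label{S:gauss}
\setcounter{equation}{0}

By (F4), for $x\ge1$,
\[
\mu(\sigma_0\sigma_x)-M^2=2\bE[\tau_0\tau_x]=2\bP(x\in D_0).
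\]
For large $x$, take $r=4^k\in(x/16,x/4]$, and consider a self-avoiding open path from $0$ to $x$. Look at its first edge leaving $[-r,r]$ and its last edge entering $[x-r,x+r]$.

If these edges coincide, an open edge joins $S_r$ to the analogous set around $x$. Under $\bP_*$, the two sets and the edges between them are independent. If the edges differ, then $A_r$ and its translate by $x$ occur disjointly, and the van den Berg--Kesten inequality \cite{BK} applies under $\bP_*$. In both cases Lemma~\ref{L:iterate} bounds the probability, and
\[
\bP_*(x\in D_0)\le Cx^{-2}\,\Gamma_k\Gamma_k',
\]
where $\Gamma_k'$ is the translate of $\Gamma_k$ by $x$.

Since $q\le1$, \eqref{qp} gives $\|q(r)\|_2\le Cp(r)^{1/2}$. Hence $\|\Gamma_k\|_2\le x^{\eps+(3-\alpha)^+/2+o(1)}$. By the Cauchy--Schwarz inequality,
\[
0\le\mu(\sigma_0\sigma_x)-M^2\le x^{-2+(3-\alpha)^++2\eps+o(1)} .
\]
When $\alpha>2$, this is summable for small $\eps$, so $0<\chi<\infty$. The theorem of Newman and Wright \cite{NW} states that a stationary, positively associated, square-integrable sequence with $0<\chi<\infty$ satisfies the invariance principle with variance $\chi$. This completes the proof.\hfill$\Box$

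\end{document}
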